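\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\N}{\overline{N}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\Z}{\mathbb{Z}^d}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Surv}{\mathrm{Surv}}

\begin{document}

\title[Almost sure CLT in the regular growth phase]{Almost sure central limit theorem for branching random walks in random environment in the whole regular growth phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study branching random walks on $\Z$ whose offspring laws are i.i.d.\ in time and space, with mean $1<m<\infty$. Whenever the normalized total population has a nondegenerate limit, we show that the empirical law of the rescaled ancestral paths converges to the Wiener measure almost surely on survival. No other assumption is made. The proof goes through an almost sure invariance principle for directed polymers in the whole weak disorder phase, the critical temperature included. Under the $K\log K$ condition the range is optimal: outside it the surviving population localizes. We also give a necessary and sufficient condition for regular growth.
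\end{abstract}

\maketitle

\section{Introduction}

Let $\mathbb N=\{0,1,\ldots\}$. For $x\in\mathbb R^d$, $|x|$ is the $\ell^1$-norm and $\|x\|$ the $\ell^\infty$-norm. The space $\mathbb W=C([0,1],\mathbb R^d)$ carries the norm $\|w\|=\sup_u\|w(u)\|$. Let $\gamma$ be the law on $\mathbb W$ of Brownian motion with covariance $\frac1dI$, let $\gamma(F)=\int F\,d\gamma$, and let $\nu$ be the marginal of $\gamma$ at time $1$. A lattice path $S$ is interpolated linearly and rescaled to $S^{(t)}=(S_{ut}/\sqrt t)_{0\le u\le1}$. The return probability of the simple random walk is $\pi_d$. Constants $C$ may change from line to line.

This paper is about the spatial spread of branching random walks in random environment (BRWRE). For a nonrandom environment, see Biggins \cite{Big}. In a random environment with square integrable normalized population, the central limit theorem for the density was proved in probability by Yoshida \cite{Y} and almost surely by Nakashima \cite{N}. Heil, Nakashima and Yoshida \cite{HNY} reached the regular growth phase, under additional moment assumptions, but with convergence in probability. We prove almost sure convergence, at the level of paths, in the whole regular growth phase and with no additional assumption. In the opposite direction, localization in the slow growth phase was proved in \cite{HY,HN} under higher moment assumptions. We obtain it under the $K\log K$ condition.

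The main step concerns directed polymers in random environment (DPRE). There the almost sure central limit theorem in the $L^2$ region goes back to Bolthausen \cite{Bo}. In the whole weak disorder phase, Comets and Yoshida \cite{CY} proved the invariance principle in probability. Lacoin \cite{L} gave a short proof, which yields almost sure convergence along a subsequence, and a local limit theorem in $L^p$ is in \cite{JL26}. Junk \cite{J2} proved the almost sure central limit theorem for a Brownian polymer, using its shear invariance, and for a lattice model with bond disorder for Lebesgue almost every small drift. To our knowledge, the almost sure statement for the standard lattice model in the whole weak disorder phase has remained open.

\subsection{Branching random walks in random environment}

Under $Q$, let $q=(q_{t,x})_{(t,x)\in\mathbb N\times\Z}$ be i.i.d.\ probability measures on $\mathbb N$. We write $Q[\cdot]$ for the expectation. Given $q$, the process has law $P^q$ and evolves as follows.
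\begin{enumerate}
\item[(i)] It starts with a single particle at the origin.
\item[(ii)] A particle $\y$ at $(t,x)$ picks a uniform unit vector $X_\y\in\Z$ and a number $K_\y$ with law $q_{t,x}$. It is succeeded by $K_\y$ children at $(t+1,x+X_\y)$. All these choices are independent.
\end{enumerate}
Put $P=\int Q(dq)P^q$. Let $K$ be the number of children of the first particle, and let
\[
m_{t,x}=\sum_kk\,q_{t,x}(k),\qquad m=Q[m_{t,x}]=E[K].
\]
We assume throughout that $1<m<\infty$. (If $m\le1$, the population dies out unless $K\equiv1$.)

Let $\B_t$ be the set of particles at time $t$, and let $S^\y$ be the path followed by the ancestors of $\y\in\B_t$. Let $N_{t,x}$ be the number of particles at $(t,x)$ and $N_t=\sum_xN_{t,x}$. We set
\[
\N_{t,x}=\frac{N_{t,x}}{m^t},\qquad \N_t=\frac{N_t}{m^t},\qquad \rho_t(x)=\frac{N_{t,x}}{N_t}\one\{N_t>0\},\qquad \rho_t^*=\max_x\rho_t(x),
\]
and $\Surv=\{N_t>0\text{ for all }t\}$. The $\sigma$-field $\F_t$ is generated by the particles up to time $t$ and the environment at times $s<t$.

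\subsection{Properties}

The martingale $\N_t$ has a limit $\N_\infty$, and $E[\N_\infty]$ equals $1$ or $0$ \cite[Theorem 1.2]{N}. These cases are called \emph{regular growth} and \emph{slow growth}. The main theorem of \cite{N} is \eqref{clt} below, under the hypothesis
\begin{equation}\label{L2}
d\ge3,\qquad E[K^2]<\infty,\qquad \alpha:=Q[m_{t,x}^2]/m^2<1/\pi_d .
\end{equation}
Our main theorem removes this hypothesis.

\begin{theorem}\label{main}
Let $d\ge1$ and $1<m<\infty$. Then, $P$-a.s.,
\begin{equation}\label{ip}
\lim_{t\to\infty}m^{-t}\sum_{\y\in\B_t}F\bigl((S^\y)^{(t)}\bigr)=\N_\infty\,\gamma(F)\qquad\text{for all }F\in C_b(\mathbb W).
\end{equation}
In particular, $P$-a.s.,
\begin{equation}\label{clt}
\lim_{t\to\infty}\sum_xf(x/\sqrt t)\,\N_{t,x}=\N_\infty\int f\,d\nu\qquad\text{for all }f\in C_b(\mathbb R^d).
\end{equation}
In the regular growth phase, $\{\N_\infty>0\}=\Surv$ a.s., so that a.s.\ on $\Surv$,
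\begin{equation}\label{dens}
\lim_{t\to\infty}\sum_xf(x/\sqrt t)\,\rho_t(x)=\int f\,d\nu\qquad\text{for all }f\in C_b(\mathbb R^d).
\end{equation}
\end{theorem}

In the slow growth phase, \eqref{ip} and \eqref{clt} are trivial. Whether \eqref{dens} can hold there is discussed next.

\subsection{Relation to directed polymers in random environment}

Let $(\omega_{t,x})$ be nonnegative i.i.d.\ weights with mean one under $Q$, and let $\alpha=Q[\omega_{0,0}^2]\le\infty$. Let $(S,P_S)$ be the simple random walk started at $0$. Define
\[
\zeta_t=\prod_{s=0}^{t-1}\omega_{s,S_s},\qquad W_t(x)=E_S[\zeta_t;S_t=x],\qquad W_t=E_S[\zeta_t].
\]
Then $W_t$ is a martingale for $\mathcal H_t=\sigma(\omega_{s,x}:s<t)$. Let $W_\infty$ be its limit and $W_*=\sup_tW_t$. \emph{Weak disorder} means $Q[W_\infty]=1$. The only alternative is \emph{strong disorder}, $W_\infty=0$ a.s.\ (Lemma \ref{sup}). A superscript $s,z$ means that a quantity is computed from the shifted weights $(\omega_{s+t,z+x})_{t,x}$.

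\begin{theorem}\label{poly}
For any nonnegative i.i.d.\ weights with mean one, $Q$-a.s.,
\[
\lim_{t\to\infty}E_S[\zeta_tF(S^{(t)})]=W_\infty\,\gamma(F)\qquad\text{for all }F\in C_b(\mathbb W).
\]
\end{theorem}

Thus the rescaled polymer measure converges to $\gamma$ a.s.\ on $\{W_\infty>0\}$. For the usual weights $e^{\beta\eta_{t,x}-\lambda(\beta)}$, with $\eta$ having all exponential moments, weak disorder holds at the critical point $\beta_c$ \cite{JL24,JL25}. So the theorem covers every $\beta\le\beta_c$.

The polymer associated with a BRWRE has weights $\omega_{t,x}=m_{t,x}/m$, and then $E^q[\N_{t,x}]=W_t(x)$. For $p>1$ put
\[
\kappa_n(p)=\sum_xQ[W_n(x)^p]\in(0,\infty].
\]

\begin{theorem}\label{sharp}
Let $d\ge1$ and $1<m<\infty$.
\begin{enumerate}
\item[(a)] Regular growth holds if and only if $E[K\log K]<\infty$ and the associated polymer is in weak disorder.
\item[(b)] In strong disorder there is a nonrandom $\varepsilon>0$ such that $\limsup_t\rho_t^*\ge\varepsilon$ a.s.\ on $\Surv$.
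\item[(c)] If $E[K\log K]<\infty$, the following are equivalent:
\begin{enumerate}
\item[(i)] regular growth holds;
\item[(ii)] $\kappa_n(1+\frac2d)\le1$ for all $n$;
\item[(iii)] $P(\Surv)>0$, and \eqref{dens} holds a.s.\ on $\Surv$;
\item[(iv)] $P(\Surv\cap\{\rho_t^*\to0\})>0$.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{remark}
One has $\kappa_n(2)\le1$ for all $n$ exactly when $\alpha\pi_d\le1$; see \eqref{gen}. So \eqref{L2} essentially becomes the exact condition once $K^2$ is replaced by $K\log K$ and the exponent $2$ by $1+\frac2d$. For polymers with exponential moments, the role of the exponent $1+\frac2d$ is known from the work of Junk and Lacoin \cite{JL24,JL25}. Part (a) is an analogue of the Kesten--Stigum theorem \cite{KS}.
\end{remark}

In view of (b), one might hope that weak disorder alone implies \eqref{dens}. This is false.

\begin{proposition}\label{example}
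For each $d\ge3$ there is a BRWRE with $K\ge1$ and bounded $m_{t,x}$ whose polymer is in weak disorder, and for which \eqref{dens} fails a.s.
\end{proposition}

We do not characterize \eqref{dens} in the remaining case, where weak disorder holds and $E[K\log K]=\infty$.

The proof of Theorem \ref{poly} uses no moment beyond the first. If the weights are revealed one at a time, in any order, then every polymer observable is a transform of the partition function martingale. We reveal them along growing parabolic boxes. Each weight then affects the different scales by geometrically decreasing amounts, and a single $\ell^2$-valued transform controls all scales at once.

\section{Proof of Theorems \ref{main}, \ref{poly} and \ref{sharp}(a)}

\subsection{Preparation}

We use Burkholder's weak type inequality \cite{Bu}. Let $f$ be a real martingale and $g$ a Hilbert space valued martingale for the same filtration, both started at $0$, with $\|g_i-g_{i-1}\|\le|f_i-f_{i-1}|$. Then $\lambda P(\sup_i\|g_i\|>\lambda)\le2\sup_iE|f_i|$ for all $\lambda>0$.

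\begin{lemma}\label{transform}
Let $(M_i)$ be a uniformly integrable martingale. Let $(h_i)$ be predictable, with values in $\mathbb R$ or $\ell^2$, and bounded in norm by a constant $C$. Then $\sum_ih_i(M_i-M_{i-1})$ converges a.s.\ in norm.
\end{lemma}

\begin{proof}
Apply the inequality to $f_i=C(M_{i\vee j}-M_j)$ and let $j\to\infty$.
\end{proof}

The first part of the next lemma is standard. The second is due to Junk \cite{J1}; we include the argument because our weights are more general.

\begin{lemma}\label{sup}
We have $Q[W_\infty]\in\{0,1\}$. In weak disorder, $Q[W_*]<\infty$.
\end{lemma}

\begin{proof}
Since $W_\infty=\sum_xW_t(x)W_\infty^{t,x}$, we have $Q[W_\infty|\mathcal H_t]=Q[W_\infty]W_t$. Letting $t\to\infty$ and taking expectations gives $Q[W_\infty]=Q[W_\infty]^2$.

In weak disorder, choose $A$ with $Q[(W_\infty-A)_+]\le\frac14$. Any convex combination $Y$ of the variables $W_\infty^{t,x}$ has mean one and satisfies $Q[(Y-A)_+]\le\frac14$. As $Y\le\frac12+A\one\{Y>\frac12\}+(Y-A)_+$, we get $Q(Y>\frac12)\ge1/(4A)$. Conditioning at the first time when $W_t>u$ yields $Q(W_\infty>u/2)\ge Q(W_*>u)/(4A)$. Now integrate over $u$.
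\end{proof}

The following lemma says that no behavior inside a box can force the walk far from it.

\begin{lemma}\label{trace}
Let $n,r\ge1$ be integers, and let $\mathcal T$ be generated by the events $\{S_s=x\}$ with $s\le n$ and $\|x\|\le r$. Then, $P_S$-a.s.,
\[
E_S\Bigl[\max_{s\le n}\|S_s\|\Bigm|\mathcal T\Bigr]\le2d\,(r+1+4\sqrt n).
\]
\end{lemma}

\begin{proof}
Put $a=r+1$. Let $Z$ be a one-dimensional simple random walk of length $\ell\le n$, and condition on $(Z_s\wedge a)_{s\le\ell}$. This fixes the maximal time intervals on which $Z\ge a$. On these intervals, the pieces of $Y=(Z-a)_+$ are independent and uniform among nonnegative nearest neighbor paths that start at $0$. Each piece must end at $0$, except that a piece ending at time $\ell$ has a free end.

Let $g_k(y)$ be the number of ways to complete a piece from height $y$ in $k$ steps. By the reflection principle, $g_k(y)/(y+1)$ equals $\frac1{k+1}\binom{k+1}{(k-y)/2}$ if the piece must end at $0$. If the end is free, it equals the average of the $y+1$ largest of the numbers $\binom kj$, $j\in\mathbb Z$. In both cases
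\[
\frac{g_k(y+1)}{y+2}\le\frac{g_k(y-1)}{y}\qquad(y\ge1).
\]
Hence $Y$ steps up from $y$ with conditional probability at most $(y+2)/(2y+2)$, which is trivially true for $y=0$ as well. Therefore $(Y_s+1)^2-3s$ is a supermartingale under the conditional law. By optional stopping, $\max Y\ge j$ has conditional probability at most $(1+3n)/(j+1)^2$. So $\max Y$ has conditional mean at most $2\sqrt{1+3n}\le4\sqrt n$.

For the walk $S$ up to time $n$, condition on the times at which the first coordinate $S^1$ moves, on the other coordinates, and on $(S_s^1\wedge a)_{s\le n}$. This information includes $\mathcal T$, so $E_S[\max_{s\le n}S_s^1|\mathcal T]\le a+4\sqrt n$. Add up the bounds for the $2d$ directions.
\end{proof}

Next we introduce the martingales. Let $v_1,v_2,\ldots$ be any enumeration of $\mathbb L=\{(s,x):|x|\le s\}$, and write $(s,x)\in S$ if $S_s=x$. Put
\[
\G_i=\sigma(\omega_{v_1},\ldots,\omega_{v_i}),\qquad \zeta^{[i]}=\prod_{j\le i:\,v_j\in S}\omega_{v_j},\qquad M_i=E_S[\zeta^{[i]}].
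\]
Then $M_i=Q[W_t|\G_i]$ for all large $t$. In weak disorder this gives $M_i=Q[W_\infty|\G_i]$, so $M_i\to W_\infty$ a.s.\ and in $L^1$.

We have $\zeta^{[i]}-\zeta^{[i-1]}=(\omega_{v_i}-1)\zeta^{[i-1]}\one\{v_i\in S\}$. So for every bounded function $G$ of the walk,
\begin{equation}\label{key}
E_S[(\zeta^{[i]}-\zeta^{[i-1]})G]=h_i(G)(M_i-M_{i-1}),\qquad h_i(G)=\frac{E_S[\zeta^{[i-1]}G;v_i\in S]}{E_S[\zeta^{[i-1]};v_i\in S]},
\end{equation}
with $0/0=0$. The coefficient $h_i(G)$ is $\G_{i-1}$-measurable.

Finally, let $\mathcal D$ be the countable family of finite maxima of the functions
\[
w\mapsto1\wedge n(r-\|w-w'\|)_+,
\]
where $n\in\mathbb N$, $r\in\mathbb Q_+$, and $w'$ ranges over a countable dense subset of $\mathbb W$. Its members are bounded, Lipschitz and of bounded support. The indicator of any open set is an increasing limit of members of $\mathcal D$. By the portmanteau theorem, weak convergence of finite measures on $\mathbb W$ to a given limit can therefore be checked on $\mathcal D\cup\{1\}$.

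\subsection{Some propositions}

We write $F_k=F(S^{(4^k)})$.

\begin{proposition}\label{dyadic}
In weak disorder, $E_S[\zeta_{4^k}F_k]\to W_\infty\gamma(F)$ a.s.\ for each $F\in\mathcal D$.
\end{proposition}

\begin{proof}
Choose an integer $R\ge1$ such that $F(w)=0$ for $\|w\|>R$. The boxes
\[
\Lambda_k=\{(s,x)\in\mathbb L:s<4^k,\ \|x\|\le R2^k\},\qquad k\ge0,
\]
increase to $\mathbb L$. Enumerate $\mathbb L$ so that $\Lambda_k=\{v_1,\ldots,v_{i_k}\}$ for every $k$, and put $i_{-1}=0$. If $F_k\ne0$, the walk stays in $\Lambda_k$ at all times $s<4^k$. Hence
\begin{equation}\label{inside}
\zeta^{[i_k]}F_k=\zeta_{4^k}F_k .
\end{equation}

Put $\overline F_k=F_k-E_S[F_k]$. Let $\mathcal T_j$ be the $\sigma$-field of Lemma \ref{trace} with $n=4^j$ and $r=R2^j$. We claim that
\begin{equation}\label{decay}
\bigl|E_S[\overline F_k|\mathcal T_j]\bigr|\le C2^{j-k}\qquad(j\le k),
\end{equation}
with a constant $C=C(d,F)$. Indeed, the path $S'_s=S_{s\vee4^j}-S_{4^j}$ is independent of $\mathcal T_j$. It is uniformly within distance $H=\max_{s\le4^j}\|S_s\|$ of $S$. Comparing $F_k$ with its value at $S'$, we bound the left side of \eqref{decay} by
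\[
\mathrm{Lip}(F)\,2^{-k}\bigl(E_S[H|\mathcal T_j]+E_S[H]\bigr).
\]
Lemma \ref{trace} now gives \eqref{decay}.

Let $i_{j-1}<i\le i_j$. For fixed weights, $\zeta^{[i-1]}\one\{v_i\in S\}$ is a nonnegative $\mathcal T_j$-measurable function of the walk. So \eqref{decay} gives $|h_i(\overline F_k)|\le C2^{j-k}$ for $k\ge j$. Consequently the predictable vectors
\[
\mathbf h_i=\bigl(h_i(\overline F_k)\one\{i\le i_k\}\bigr)_{k\ge0}
\]
are bounded in $\ell^2$ by a constant. By Lemma \ref{transform}, $\sum_i\mathbf h_i(M_i-M_{i-1})$ converges a.s.\ to an element of $\ell^2$. By \eqref{key} and \eqref{inside}, its $k$th coordinate is
\[
E_S[\zeta^{[i_k]}\overline F_k]=E_S[\zeta_{4^k}F_k]-M_{i_k}E_S[F_k],
\]
which therefore tends to $0$. Finally, $M_{i_k}\to W_\infty$ a.s., and $E_S[F_k]\to\gamma(F)$ by Donsker's theorem.
\end{proof}

For $t\ge1$, define $k(t)$ by $4^{k(t)-1}\le t<4^{k(t)}$, and put $k(0)=0$.

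\begin{proposition}\label{between}
In weak disorder, $E_S[\zeta_tF_{k(t)}]\to W_\infty\gamma(F)$ a.s.\ for each $F\in\mathcal D$.
\end{proposition}

\begin{proof}
This time enumerate $\mathbb L$ in order of nondecreasing time. For $v_i=(s,x)$ put $h_i=h_i(F_{k(s)})$, so that $|h_i|\le1$. By Lemma \ref{transform}, $\sum_ih_i(M_i-M_{i-1})$ converges a.s. By \eqref{key},
\[
E_S[(\zeta_{4^{k(t)}}-\zeta_t)F_{k(t)}]
\]
is the sum of the consecutive terms of this series whose times lie in $[t,4^{k(t)})$. It thus tends to $0$ a.s., and Proposition \ref{dyadic} finishes the proof.
\end{proof}

We now compare the BRWRE with its polymer. Fix $F\in\mathcal D\cup\{1\}$. For a nearest neighbor path $\sigma=(\sigma_0=0,\ldots,\sigma_r)$ and $t\ge r\vee1$, put
\[
g_t(\sigma)=E_S\Bigl[F(S^{(t)})\prod_{s=r}^{t-1}\omega_{s,S_s}\Bigm|(S_0,\ldots,S_r)=\sigma\Bigr],\qquad U_{r,t}=m^{-r}\sum_{\y\in\B_r}g_t(S^\y).
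\]
Thus $U_{t,t}$ is the quantity whose limit is taken in \eqref{ip}. If $\sigma$ and $\sigma'$ have the same length $r$ and the same endpoint $x$, then
\begin{equation}\label{g}
|g_t(\sigma)|\le W_*^{r,x},\qquad |g_t(\sigma)-g_t(\sigma')|\le Cr\,t^{-1/2}\,W_*^{r,x}.
\end{equation}

\begin{proposition}\label{noise}
Assume weak disorder and $E[K\log K]<\infty$. Then
\[
\sum_{r\ge0}E\Bigl[\sup_{t>r}|U_{r+1,t}-U_{r,t}|\Bigr]<\infty .
\]
\end{proposition}

\begin{proof}
Fix $r$ and write $\hat E=E[\,\cdot\,|\F_r,q]$. Let $\sigma e$ be the path $\sigma$ extended by the step $e$. Since $g_t(\sigma)=\frac1{2d}\omega_{r,\sigma_r}\sum_{|e|=1}g_t(\sigma e)$ for $t>r$, we have
\[
U_{r+1,t}-U_{r,t}=m^{-r-1}\sum_{\y\in\B_r}\sum_{|e|=1}(\eta'_{\y,e}+\eta''_{\y,e})\,g_t(S^\y e).
\]
Here $L=m^{r/4}$, and $\eta'_{\y,e}$ and $\eta''_{\y,e}$ are obtained by centering
\[
K_\y\one\{K_\y\le L,\,X_\y=e\}\qquad\text{and}\qquad K_\y\one\{K_\y>L,\,X_\y=e\}
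\]
under $\hat E$. The variables $W_*^{r+1,z}$ are independent of $\F_{r+1}$, and they are integrable by Lemma \ref{sup}.

By \eqref{g}, the supremum over $t$ of the terms containing $\eta''$ has mean at most
\[
2m^{-1}Q[W_*]\,E[K;K>m^{r/4}].
\]
This is summable in $r$ because $E[K\log K]<\infty$.

For the terms containing $\eta'$, fix $x$ and $e$, and a path $\sigma$ of length $r$ ending at $x$. With sums over the particles at $(r,x)$, write
\[
\Sigma_t:=\sum_\y\eta'_{\y,e}\,g_t(S^\y e)=g_t(\sigma e)\sum_\y\eta'_{\y,e}+\Sigma'_t .
\]
Under $\hat E$ the $\eta'_{\y,e}$ are independent, centered and bounded by $L$, while the values of $g_t$ are constants. Using \eqref{g} for the second estimate, we get
\[
\hat E\Bigl|\sum_\y\eta'_{\y,e}\Bigr|\le L\sqrt{N_{r,x}},\qquad
\hat E[(\Sigma'_t)^4]\le3N_{r,x}^2\bigl(CL(r+1)W_*^{r+1,x+e}\bigr)^4t^{-2}.
\]
Summing the fourth moments over $t$ gives
\[
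\hat E\Bigl[\sup_{t>r}|\Sigma_t|\Bigr]\le C(r+1)L\sqrt{N_{r,x}}\,W_*^{r+1,x+e}.
\]
Now $E[\sqrt{N_{r,x}}]\le m^{r/2}$, and at most $(2r+1)^d$ sites $x$ occur. So these terms contribute at most $C(r+1)^{d+1}m^{-r/4}$, which is summable.
\end{proof}

\subsection{Proof of the results}

\begin{proof}[Proof of Theorem \ref{poly}]
In strong disorder there is nothing to prove. In weak disorder, Proposition \ref{between} and $W_t\to W_\infty$ show that, a.s., the measures
\[
\mu_t=E_S[\zeta_t;S^{(4^{k(t)})}\in\cdot\,]
\]
converge weakly to $W_\infty\gamma$. Let $\theta_\lambda w=(w(\lambda u)/\sqrt\lambda)_{0\le u\le1}$ and $\lambda_t=t/4^{k(t)}\in[\frac14,1]$. Then $S^{(t)}=\theta_{\lambda_t}S^{(4^{k(t)})}$. The map $(\lambda,w)\mapsto\theta_\lambda w$ is continuous, and each $\theta_\lambda$ preserves $\gamma$. Hence $\mu_t\circ\theta_{\lambda_t}^{-1}\to W_\infty\gamma$ along every subsequence on which $\lambda_t$ converges, and so along the full sequence.
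\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(a)]
Assume weak disorder and $E[K\log K]<\infty$. For $F=1$ we have $U_{0,t}=W_t$ and $U_{t,t}=\N_t$. Lemma \ref{sup} and Proposition \ref{noise} give $E[\sup_t\N_t]<\infty$, hence regular growth.

In strong disorder, Fatou's lemma gives $E^q[\N_\infty]\le W_\infty=0$.

Finally, suppose $E[K\log K]=\infty$. Let $N_t^T$ count the particles at time $t$ none of whose ancestors at a time $s\in[T,t)$ had more than $m^{2s}$ children. Since $\sum_sE[K;K>m^{2s}]=\infty$,
\[
m^{-t}E[N_t^T]=\prod_{s=T}^{t-1}\bigl(1-m^{-1}E[K;K>m^{2s}]\bigr)\longrightarrow0 .
\]
Thus $\liminf_tm^{-t}N_t^T=0$ a.s.\ for each $T$. On the other hand, $\sup_t\N_t<\infty$ a.s., so $N_{s+1}\le m^{2s}$ for all large $s$. Hence a.s.\ there is a $T$ with $N_t^T=N_t$ for all $t$, and $\N_\infty=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume regular growth. By Theorem \ref{sharp}(a), Proposition \ref{noise} applies. Let $F\in\mathcal D\cup\{1\}$, fix $r$, and put $\tilde S_s=S_{r+s}-S_r$. Since the steps have length one, $\|S^{(t)}-\tilde S^{(t-r)}\|\le3r/\sqrt t$. Theorem \ref{poly} for the shifted weights therefore gives, a.s.,
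\[
\lim_{t\to\infty}U_{r,t}=\gamma(F)\,U_r,\qquad\text{where }U_r=\sum_x\N_{r,x}W_\infty^{r,x}.
\]
By Proposition \ref{noise}, a.s.,
\[
\sup_{t>r}|U_{t,t}-U_{r,t}|\le\sum_{s\ge r}\sup_{t>s}|U_{s+1,t}-U_{s,t}|\longrightarrow0\qquad(r\to\infty).
\]
The case $F=1$ shows that $U_r\to\N_\infty$. The general case then shows that $U_{t,t}\to\gamma(F)\N_\infty$. As $\mathcal D$ is countable, this proves \eqref{ip}, and \eqref{clt} is a special case.

Looking at the descendants of a single particle, we see that $P(\N_\infty>0|\F_t)\ge P(\N_\infty>0)>0$ on $\{N_t>0\}$. By L\'evy's zero--one law, $\N_\infty>0$ a.s.\ on $\Surv$. The reverse inclusion is clear, and \eqref{dens} follows.
\end{proof}

\section{Proof of Theorem \ref{sharp}(b), (c) and Proposition \ref{example}}

\subsection{Preparation}

A convex function $\Phi$ on $[0,\infty)$ with $\Phi(0)=0$ is superadditive. Hence
\begin{equation}\label{super}
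\sum_yQ[\Phi(W_{t+n}(y))|\mathcal H_t]\ge\sum_x\sum_yQ[\Phi(rW_n(y))]\Big|_{r=W_t(x)}
\end{equation}
for nonnegative such $\Phi$. In particular $\kappa_{t+n}(p)\ge\kappa_t(p)\kappa_n(p)$. So either $\kappa_n(p)\le1$ for all $n$, or $\sup_n\kappa_n(p)=\infty$.

Let $\tau_1$ be the first positive time at which two independent walks from $0$ meet. It is finite with probability $\pi_d$. Decomposing over the meeting times gives
\begin{equation}\label{gen}
\sum_{n\ge0}\kappa_n(2)z^n=\sum_{k\ge0}\bigl(\alpha E[z^{\tau_1}]\bigr)^k,\qquad0<z<1 .
\end{equation}
If $\alpha\pi_d>1$, this diverges for some $z<1$, so $\kappa_n(2)$ is unbounded. If $\alpha\pi_d\le1$, the $\kappa_n(2)$ are renewal probabilities and are at most $1$.

We quote one further result. Let $V$ be the number of meetings of two independent simple random walks $S$ and $\tilde S$, and let
\[
\alpha_*=\sup\{z\ge1:E_S[z^V]<\infty\text{ for a.e.\ }\tilde S\}.
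\]
Then $\alpha_*>1/\pi_d$ for $d\ge3$. See \cite[Section 1.4]{BS} for $d\ge4$, and \cite{BT} together with the appendix to \cite{JL24} for $d=3$.

By Birkner's criterion \cite{Bi}, $\alpha<\alpha_*$ implies weak disorder. The argument applies to general weights. Under $W_t\,dQ$, the weights are size-biased along an independent walk $\tilde S$, and the mean of $W_t$ given $\tilde S$ is at most $E_S[\alpha^V]<\infty$. So the laws of $W_t$ under $W_t\,dQ$ are tight, which is uniform integrability.

For $d\le2$, the inequality $\alpha\pi_d\le1$ forces $\omega\equiv1$. Thus, in every dimension,
\begin{equation}\label{birkner}
\alpha\pi_d\le1\quad\Longrightarrow\quad\text{weak disorder}.
\end{equation}
The quoted result is needed only when $\alpha\pi_d=1$, since $W_t$ is bounded in $L^2$ when $\alpha\pi_d<1$.

\begin{lemma}\label{drift}
Let $(X_t)$ be nonnegative and adapted to a filtration $(\mathcal A_t)$, with $E[X_\sigma]\le c$ for all bounded stopping times $\sigma$. Let $n\ge1$ and $T\ge0$, and let $\tau$ be a stopping time. If $E[X_{t+n}|\mathcal A_t]\ge2X_t$ on $\{T\le t<\tau\}$, then $E[\sum_{T\le t<\tau}X_t]\le nc$.
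\end{lemma}

\begin{proof}
Fix $j\in[T,T+n)$ and $k_0$. Put $t_k=j+kn$ and $\sigma=k_0\wedge\inf\{k:t_k\ge\tau\}$. Then
\[
E\Bigl[\sum_{k<\sigma}X_{t_k}\Bigr]\le E\Bigl[\sum_{k<\sigma}(X_{t_{k+1}}-X_{t_k})\Bigr]\le E[X_{t_\sigma}]\le c .
\]
Let $k_0\to\infty$ and sum over $j$.
\end{proof}

The restarting argument in the next lemma is taken from \cite{JL24,JL25}. Put $\Gamma=\sup_{t,x}W_t(x)$.

\begin{lemma}\label{tail}
If $p>1$ and $\kappa_n(p)\le1$ for all $n$, then $Q(\Gamma>u)\le u^{-p}$ for $u>1$. In particular $Q[\Gamma]<\infty$.
\end{lemma}

\begin{proof}
Fix $T$ and let $\theta=Q(\max_{t\le T,\,x}W_t(x)>u)$. Restart at the first time at which the level $u$ is exceeded, from a site where this happens, and use $W_{t+s}(x+y)\ge W_t(x)W_s^{t,x}(y)$. Repeating this $j$ times gives
\[
\theta^j\le Q\Bigl(\max_{t\le jT,\,x}W_t(x)>u^j\Bigr)\le u^{-jp}\sum_{t\le jT}\kappa_t(p)\le(jT+1)u^{-jp}.
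\]
Take $j$th roots, let $j\to\infty$, and then let $T\to\infty$.
\end{proof}

\subsection{Some propositions}

For weights with exponential moments, the next proposition follows from \cite{JL24,JL25}. The proof below needs only the first moment.

\begin{proposition}\label{criterion}
If $\kappa_n(p)\le1$ for some $p>1$ and all $n$, then weak disorder holds.
\end{proposition}

\begin{proof}
By \eqref{birkner} we may assume $\alpha\pi_d>1$. By \eqref{gen} and monotone convergence, there are $n$ and $A\ge1$ with
\[
\sum_yQ[W_n(y)^2;W_n(y)\le A]\ge2 .
\]
Let $u\ge1$ and $\tau=\inf\{t:\max_xW_t(x)>u\}$. Put $\Phi(r)=r^2$ for $r\le Au$ and $\Phi(r)=2Aur-A^2u^2$ for $r>Au$. Let $X_t=\sum_x\Phi(W_t(x))$, so that $X_t\le2AuW_t$. On $\{t<\tau\}$ we have $X_t=\sum_xW_t(x)^2$, and \eqref{super} gives $Q[X_{t+n}|\mathcal H_t]\ge2X_t$. By Lemma \ref{drift},
\begin{equation}\label{qv}
Q\Bigl[\sum_{t<\tau}\sum_xW_t(x)^2\Bigr]\le2Anu .
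\end{equation}

Enumerate $\mathbb L$ in order of nondecreasing time. The nonnegative martingale $(M_i)$ has $(W_t)$ as a subsequence, so it converges to $W_\infty$. For $v_i=(t,x)$ put $b_i=W_t(x)\omega_{t,x}$. Then $M_i-M_{i-1}=b_i-Q[b_i|\G_{i-1}]$. Also
\[
W_{t+1}(y)=\frac1{2d}\sum_{|x-y|=1}W_t(x)\omega_{t,x}.
\]
Hence $b_i\le2dW_{t+1}(x+e)$ for a fixed unit vector $e$. So $b^*:=\sup_ib_i\le2d\Gamma$, which is integrable by Lemma \ref{tail}.

Let $\iota=\inf\{i:b_i>u\}$. The last display shows that $t<\tau$ whenever $v_i=(t,x)$ and $i\le\iota$. Therefore, by \eqref{qv},
\[
Q\Bigl[\sum_{i\le\iota}(b_i\wedge u)^2\Bigr]\le4d^2\,Q\Bigl[\sum_{t<\tau}\sum_xW_t(x)^2+uW_\tau\one\{\tau<\infty\}\Bigr]\le Cu,
\]
with $C$ independent of $u$.

Write $M_{i\wedge\iota}=1+M_i'+M_i''$, where $M'$ and $M''$ are the compensated sums of $b_j\one\{b_j\le u\}$ and of $b_j\one\{b_j>u\}$ over $j\le i\wedge\iota$. Only the term $j=\iota$ of the second sum can be nonzero. Thus
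\[
\sup_iQ[(M_i')^2]\le Cu,\qquad Q\Bigl[\sup_i|M_i''|\Bigr]\le2Q[b^*;b^*>u].
\]
In particular $(M_{i\wedge\iota})$ is uniformly integrable. Since $\{\iota<\infty\}=\{b^*>u\}$, the Cauchy--Schwarz inequality gives
\begin{align*}
1&=Q[W_\infty;\iota=\infty]+Q[M_\iota;\iota<\infty]\\
&\le Q[W_\infty]+Q(b^*>u)+\sqrt{Cu\,Q(b^*>u)}+2Q[b^*;b^*>u].
\end{align*}
Letting $u\to\infty$, we obtain $Q[W_\infty]=1$.
\end{proof}

The use of a bounded functional with positive drift to prove localization goes back to Carmona and Hu \cite{CH}. Their functional is quadratic. Ours is a sum of $p$th powers.

\begin{proposition}\label{local}
Suppose that $p>1$ and $\kappa_n(p)>1$ for some $n$. Then there is $\varepsilon>0$ such that
\[
\sum_t\sum_x\rho_t(x)^p<\infty\qquad\text{a.s.\ on }\{\limsup_t\rho_t^*<\varepsilon\}.
\]
\end{proposition}

\begin{proof}
Put $X_t=\sum_x\rho_t(x)^p\in[0,1]$ and $A=2(2\cdot3^p+1)$. Choose $n$ with $\kappa_n(p)>A$. Let $W_n^L(y)$ be defined from the weights $m^{-1}\sum_{k\le L}k\,q_{t,x}(k)$. By monotone convergence, we can fix $L$ with $\sum_yQ[W_n^L(y)^p]\ge A$.

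Condition on $\F_t$, with $N_t>0$. Let $R_x$ be the number of descendants at time $t+n$ of the particles at $(t,x)$, divided by $m^nN_t$. Thus $E[R_x|\F_t]=\rho_t(x)$. Put $R=\sum_xR_x$. Define $D_{x,y}$ like $R_x$, but count only those descendants at $y$ whose ancestors at times $t,\ldots,t+n-1$ each had at most $L$ children. Put $Y_x=\sum_yD_{x,y}^p$. By Jensen's inequality given $q$,
\[
E[Y_x|\F_t]\ge A\rho_t(x)^p,\qquad\text{while}\qquad Y_x\le(L/m)^{np}\rho_t(x)^p .
\]
By superadditivity, $X_{t+n}\ge3^{-p}\one\{R\le3\}\sum_xY_x$.

For fixed $x$, write $R=R'+R''$ with $R'=\sum_{|z-x|\le2n}R_z$. Given $\F_t$, the variable $R''$ is independent of $Y_x$. Markov's inequality gives $P(R''\le2|\F_t)\ge\frac12$ and $P(R'>1|\F_t)\le(4n+1)^d\rho_t^*$. Hence
\[
E[Y_x\one\{R\le3\}|\F_t]\ge\Bigl(\frac A2-(L/m)^{np}(4n+1)^d\rho_t^*\Bigr)\rho_t(x)^p .
\]
Let $\varepsilon=(L/m)^{-np}(4n+1)^{-d}$. Summing over $x$ gives $E[X_{t+n}|\F_t]\ge2X_t$ on $\{\rho_t^*\le\varepsilon\}$, and this is trivially true when $N_t=0$. For each $T$, apply Lemma \ref{drift} with $\tau=\inf\{t\ge T:\rho_t^*>\varepsilon\}$.
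\end{proof}

\subsection{Proof of the results}

\begin{proof}[Proof of Theorem \ref{sharp}(b)]
Let $p=1+\frac1d$. In strong disorder, Proposition \ref{criterion} gives $\kappa_n(p)>1$ for some $n$. On $\Surv$, the probability $\rho_t$ is carried by at most $(2t+1)^d$ sites. So $\sum_x\rho_t(x)^p\ge(2t+1)^{-1}$ by H\"older's inequality. This is not summable, and Proposition \ref{local} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(c)]
Theorem \ref{main} gives (i)$\Rightarrow$(iii). Since $\nu$ has no atoms, \eqref{dens} implies $\rho_t^*\to0$, so (iii)$\Rightarrow$(iv). Parts (b) and (a) give (iv)$\Rightarrow$(i). Proposition \ref{criterion} and part (a) give (ii)$\Rightarrow$(i).

Finally, assume (iii). Almost surely on $\Surv$ we have $\rho_t^*\to0$, and for large $t$ a fixed positive fraction of $\rho_t$ lies in $\{\|x\|\le\sqrt t\}$. By H\"older's inequality, $\sum_x\rho_t(x)^{1+2/d}\ge c/t$ for large $t$, with $c>0$. Proposition \ref{local} then forces (ii).
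\end{proof}

\begin{proof}[Proof of Proposition \ref{example}]
Let $p=1+\frac2d$ and let $J\ge2$ be an integer. Consider the weights associated with the environment in which $m_{t,x}=J$ with probability $\theta$ and $m_{t,x}=1$ otherwise. For $\theta=1/J$ we have $\kappa_1(p)\ge(2d)^{1-p}J^{-1}(J/2)^p$, and we fix $J$ so large that this exceeds $1$. For $\theta$ near $1$, weak disorder holds because $\alpha\pi_d<1$.

Apply Theorem \ref{sharp} to the BRWRE in which each particle at $(t,x)$ has exactly $m_{t,x}$ children. It shows that weak disorder is equivalent to $\sup_n\kappa_n(p)\le1$, a closed condition on $\theta$. So there is a smallest $\theta_c\in(1/J,1)$ with weak disorder. Choose $1/J=\theta_0<\theta_1<\cdots$ increasing to $\theta_c$, and put $\theta_{-1}=0$.

Let $1=L_0<L_1<\cdots$ be integers, to be chosen inductively. Each time--space site independently has type $k\in\mathbb N$ with probability $\theta_k-\theta_{k-1}$, and type $\infty$ otherwise. At a site of finite type $k$, a particle has $1+(J-1)L_k$ children with probability $1/L_k$, and one child otherwise. At a site of type $\infty$ it has one child. The associated polymer has parameter $\theta_c$, so it is in weak disorder.

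In the \emph{$k$th approximation}, all types greater than $k$ are treated as $\infty$. This model depends only on $L_0,\ldots,L_k$, and its mean $m'$ is less than $J$. Its polymer has parameter $\theta_k$ and is in strong disorder. By Theorem \ref{sharp}(b), there is $\varepsilon>0$ such that in this model $\rho_t^*>\varepsilon$ infinitely often a.s.

Staying in the $k$th approximation, choose $n$ with $\varepsilon J^n\ge2(m')^n$. Condition on $\F_t$ and suppose $\rho_t(x)>\varepsilon$. With a fixed positive probability, all sites $(t+s,z)$ with $0\le s<n$ and $|z-x|\le s$ have type $0$. In that case the ball $\{y:|y-x|\le n\}$ holds at least $\varepsilon J^nN_t$ particles at time $t+n$. Lineages that end outside the ball avoid these sites, so their number has conditional mean at most $(m')^nN_t$. With conditional probability at least $\frac12$, the ball therefore carries at least half of $\rho_{t+n}$. By the conditional Borel--Cantelli lemma, this happens infinitely often a.s. Hence there is $T_k$ such that the event
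\[
A_k=\{\text{for some }t\in[k,T_k],\text{ a ball of radius }t^{1/4}\text{ carries at least half of }\rho_t\}
\]
has probability at least $1-2^{-k}$ in the $k$th approximation.

Now take $L_{k+1}>L_k\vee2^kT_kJ^{T_k}$. The full model can be coupled to agree with its $k$th approximation until a particle at a site of finite type greater than $k$ has more than one child. This occurs before time $T_k$ with probability at most $T_kJ^{T_k}/L_{k+1}\le2^{-k}$. So $P(A_k)\ge1-2^{1-k}$ in the full model, and a.s.\ $A_k$ occurs for all large $k$. Since $\nu$ has no atoms, this is incompatible with \eqref{dens}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} Q. Berger and F. L. Toninelli (2010). On the critical point of the random walk pinning model in dimension $d=3$. \emph{Electron. J. Probab.} \textbf{15} 654--683.

\bibitem{Big} J. D. Biggins (1990). The central limit theorem for the supercritical branching random walk, and related results. \emph{Stochastic Process. Appl.} \textbf{34} 255--274.

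\bibitem{Bi} M. Birkner (2004). A condition for weak disorder for directed polymers in random environment. \emph{Electron. Commun. Probab.} \textbf{9} 22--25.

\bibitem{BS} M. Birkner and R. Sun (2010). Annealed vs quenched critical points for a random walk pinning model. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{46} 414--441.

\bibitem{Bo} E. Bolthausen (1989). A note on the diffusion of directed polymers in a random environment. \emph{Comm. Math. Phys.} \textbf{123} 529--534.

\bibitem{Bu} D. L. Burkholder (1991). Explorations in martingale theory and its applications. In \emph{\'Ecole d'\'Et\'e de Probabilit\'es de Saint-Flour XIX}. Lecture Notes in Math. \textbf{1464} 1--66. Springer, Berlin.

\bibitem{CH} P. Carmona and Y. Hu (2006). Strong disorder implies strong localization for directed polymers in a random environment. \emph{ALEA} \textbf{2} 217--229.

\bibitem{CY} F. Comets and N. Yoshida (2006). Directed polymers in random environment are diffusive at weak disorder. \emph{Ann. Probab.} \textbf{34} 1746--1770.

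\bibitem{HN} H. Heil and M. Nakashima (2011). A remark on localization for branching random walks in random environment. \emph{Electron. Commun. Probab.} \textbf{16} 323--336.

\bibitem{HNY} H. Heil, M. Nakashima and N. Yoshida (2011). Branching random walks in random environment are diffusive in the regular growth phase. \emph{Electron. J. Probab.} \textbf{16}, paper no.~48.

\bibitem{HY} Y. Hu and N. Yoshida (2009). Localization for branching random walks in random environment. \emph{Stochastic Process. Appl.} \textbf{119} 1632--1651.

\bibitem{J1} S. Junk (2022). New characterization of the weak disorder phase of directed polymers in bounded random environments. \emph{Comm. Math. Phys.} \textbf{389} 1087--1097.

\bibitem{J2} S. Junk. Stability of weak disorder phase for directed polymer with applications to limit theorems. arXiv:2105.04082.

\bibitem{JL24} S. Junk and H. Lacoin. Strong disorder and very strong disorder are equivalent for directed polymers. arXiv:2402.02562.

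\bibitem{JL25} S. Junk and H. Lacoin. Coincidence of critical points for directed polymers for general environments and random walks. arXiv:2502.04113.

\bibitem{JL26} S. Junk and H. Lacoin. Local limit theorem for directed polymers in a random environment in the full weak disorder regime. arXiv:2611.02998.

\bibitem{KS} H. Kesten and B. P. Stigum (1966). A limit theorem for multidimensional Galton--Watson processes. \emph{Ann. Math. Statist.} \textbf{37} 1211--1223.

\bibitem{L} H. Lacoin. A short proof of diffusivity for the directed polymers in the weak disorder phase. arXiv:2410.07068.

\bibitem{N} M. Nakashima (2011). Almost sure central limit theorem for branching random walks in random environment. \emph{Ann. Appl. Probab.} \textbf{21} 351--373.

\bibitem{Y} N. Yoshida (2008). Central limit theorem for branching random walks in random environment. \emph{Ann. Appl. Probab.} \textbf{18} 1619--1635.

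\end{thebibliography}

\end{document}
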